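\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RN}{\mathbb{R}}
\newcommand{\FER}{\ensuremath{\forall\exists\RN}}
\newcommand{\AU}{\textsf{\upshape AREA UNIVERSALITY}}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Area Universality and the Second Level of the Theory of the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that it is \FER-complete to decide whether a plane graph is area-universal, that is, whether every assignment of positive areas to its inner faces is realized by a straight-line drawing. This proves a conjecture of Dobbins, Kleist, Miltzow and Rz\k{a}\.{z}ewski. The reduction fixes no area and no vertex position. It builds a graph that compares its own areas, and that is hard to draw only if they are in the right proportions.
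\end{abstract}

{\bfseries\noindent Keywords: }
area universality, graph drawing, theory of the reals, real hierarchy, computational complexity.

{\bfseries\noindent MSC Classification: }
68Q17, 68R10, 05C62, 14P10

\section{Introduction}

The class \FER\ consists of the problems that reduce in polynomial time to deciding $\forall\exists$-sentences over the real numbers. Jungeblut, Kleist and Miltzow~\cite{JKM} showed that bounding the Hausdorff distance of semialgebraic sets is complete for the strict version of this class, and D'Costa, Lefaucheux, Neumann, Ouaknine and Worrell~\cite{DC} did the same for the complement of an escape problem in linear dynamics. Schaefer and \v{S}tefankovi\v{c}~\cite{SS} then proved that the strict version is the whole class.

The problem for which the class was named has remained unclassified. Dobbins, Kleist, Miltzow and Rz\k{a}\.{z}ewski~\cite{DKMR} introduced the notation \FER\ in order to study drawings with prescribed face areas, and they conjectured that recognizing area-universal graphs is \FER-complete. We prove their conjecture. Section~\ref{sec:flows} turns a sentence into a flow problem, Section~\ref{sec:graph} turns the flow problem into a graph, and Sections~\ref{sec:sound} and~\ref{sec:complete} verify the two directions of the reduction. We first state the result and explain what the construction has to achieve.

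\subsection*{Area Universality}

A {\em drawing} of a plane graph $G$ is a planar straight-line drawing with the same outer face and the same oriented inner faces as $G$. The graph is {\em area-universal} if for every assignment of positive reals to its inner faces there is a drawing in which each inner face has its assigned area. \AU\ is the problem of deciding whether a given plane graph has this property.

Ringel~\cite{R} observed that the octahedron is not area-universal. Plane cubic graphs are area-universal, by a theorem of Thomassen~\cite{T}, and so are plane $3$-trees~\cite{BV}. Kleist showed that $1$-subdivisions are area-universal while Eulerian triangulations other than the triangle are not~\cite{K1}, and she found a family of triangulations in which the answer alternates with the number of vertices~\cite{K2}.

Dobbins, Kleist, Miltzow and Rz\k{a}\.{z}ewski~\cite{DKMR} proved that \AU\ lies in \FER, and they proved hardness for two variants. One drops planarity and fixes some of the areas; it is \FER-complete. The other fixes all areas and some vertex positions; it is $\exists\RN$-complete. The original problem is listed as open in~\cite[CG-Open33]{SCM}, and we are not aware of any published hardness result for it.

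\begin{theorem}\label{thm:main}
\AU\ is \FER-complete, even for connected graphs.
\end{theorem}

\begin{corollary}
\AU\ is $\exists\RN$-hard, $\forall\RN$-hard and $\Pi^p_2$-hard.
\end{corollary}

\subsection*{Gadgets Without Constants}

Think of the areas as chosen by an adversary. Three difficulties arise.

First, nothing can be fixed in place. We use pieces of the octahedron to build {\em rods}. A rod can be drawn along a very steep zigzag whatever its areas are, and for suitable areas it has to be drawn that way. Position along the zigzag then serves as a coordinate, in which rods behave like rigid bars and paths behave like strings. This gives us one-dimensional linkages, a classical source of hardness~\cite{HJW}.

Second, we need exact arithmetic. Two triangles with a common apex and with bases on opposite sides of a strip leave gaps that other faces have to fill. If there is only just enough area to fill all gaps, every such apex lies in the middle of its strip, and the filling faces satisfy exact equations, one of which is a multiplication.

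Third, the adversary need not choose areas that are just enough. We therefore give the graph many ways of being drawn. One of them solves the given sentence. Each of the others becomes available when a certain inequality between the areas fails, and a linkage ensures that at least one way is taken.

\subsection*{A Word on Infinitesimals}

In Section~\ref{sec:sound} we work in a field of hyperreal numbers~\cite{G}. For a fixed graph, area universality is a first-order statement, so an area-universal graph also realizes all positive hyperreal areas. We write $\st$ for the standard part, and $O(\alpha)$ for a finite multiple of $\alpha$. A finite number is {\em appreciable} if it is not infinitesimal. The area of the triangle $abc$ is $[a,b,c]$.

\section{From Sentences to Flows}\label{sec:flows}

We reduce from the following problem.

\begin{theorem}[Schaefer, \v{S}tefankovi\v{c}~{\cite[Proposition 2.18]{SS}}]\label{thm:SS}
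It is \FER-complete to decide $(\forall x\in[-1,1]^n)(\exists y\in[-1,1]^m)\ f(x,y)=0$ for integer polynomials $f$ of degree at most $4$.
\end{theorem}

After an affine substitution the sentence is
\[\Phi=(\forall x\in[0,1]^n)(\exists y\in[0,1]^m)\ f(x,y)=0.\]
By compactness the counterexamples $x$ form a relatively open set, so a false $\Phi$ has a counterexample in $(0,1)^n$.

A {\em network} is a connected plane directed graph with two kinds of nodes. Every edge carries a non-negative {\em inflow} at its tail and a non-negative {\em outflow} at its head, and each node constrains the flows at that node.
\begin{itemize}
\item A {\em sum node} has at most two inputs and at most one output. The total input equals the total output.
\item A {\em product node} has inputs $h_1,h_2$ and outputs $X_1,Y_1,X_2,Y_2$, in the cyclic order $h_1,Y_1,Y_2,h_2,X_2,X_1$. There must be $t\in[0,1]$ and $s\in\RN$ with
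\begin{equation}\label{eq:prod}
\begin{aligned}
X_1&=th_1+s, &\qquad Y_1&=(1-t)h_1+s,\\
X_2&=th_2-s, & Y_2&=(1-t)h_2-s.
\end{aligned}
\end{equation}
\end{itemize}
A {\em mode} puts every edge into one of four states. For an edge of capacity $c>0$ they have the following meaning.
\begin{center}
\begin{tabular}{l|l}
pass & inflow $=$ outflow $\leq c$\\
source & inflow $=0$, outflow $=c$\\
sink & inflow $\leq c$, outflow $=0$\\
off & inflow $=$ outflow $=0$
\end{tabular}
\end{center}
The mode is {\em solvable} if there are flows satisfying all these conditions. Its {\em excess} is the total capacity of its sources minus that of its sinks.

\begin{proposition}\label{prop:flows}
From $\Phi$ we can construct in polynomial time a network and a list of modes, one of them called the main mode, with the following properties.
\begin{itemize}
\item[$(i)$] If $\Phi$ is true, then for all positive capacities some listed mode is solvable.
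\item[$(ii)$] If $\Phi$ is false, there are positive capacities $c_\varepsilon$, continuous in $\varepsilon\in[0,1]$, such that the main mode has excess $0$ and is unsolvable for $c_0$, and every other listed mode has excess at least $\varepsilon$ for $c_\varepsilon$.
\end{itemize}
\end{proposition}

\begin{proof}
A {\em loose} edge has an end at a sum node of degree $1$ and is off in all modes. A product node with $h_2,X_2,Y_2$ loose is a {\em split}: it divides $h_1$ arbitrarily between $X_1$ and $Y_1$. If instead $h_2,X_1,Y_1$ are off, it {\em halves}: $X_2=Y_2=h_1/2$. With halving and sum nodes we can split off any dyadic fraction of a flow.

\smallskip
{\bfseries\noindent The main mode.}
We call its sources {\em supplies} and its sinks {\em drains}. The supplies form {\em groups} of one or two edges. For now, let each group have total capacity $1$, let each drain have capacity $1$, and ignore planarity.

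With new existential variables for the monomials, $f=0$ becomes a system of equations $z_k=z_iz_j$ and one linear equation, over $[0,1]$. Each variable $z$ is represented by two flows $z$ and $1-z$. For a universal variable they come from a group of two supplies. For an existential variable they come from one supply and a split.

Consider an equation $\sum\alpha_ig_i=\gamma$ between flows $g_i$, with positive dyadic $\alpha_i$ and $\gamma$. After dividing by a large power of $2$ we can split off the flows $\alpha_ig_i$, and $\gamma<1$. We add these flows to a flow $1-\gamma$ split off from a new supply, and send the sum to a drain. The drain is full exactly if the equation holds. Every linear equation in the variables can be written in this form, using $z+(1-z)=1$.

For $z_k=z_iz_j$ we use a product node with $h_1=1$ from a new supply and $h_2=\beta z_j$ for a small dyadic $\beta$, and we impose
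\[X_1+(1-z_i)=1,\qquad Y_1+z_i=1,\qquad X_2+\beta(1-z_k)=\beta.\]
The first two equations say that $s=0$ and $t=z_i$, and then the third says $z_k=z_iz_j$.

So far there are fewer drains than groups. We add up all unused flows and split the sum among enough new drains to make the two numbers equal, say to $B$. The network is acyclic, so all flows are at most $B$.

Now draw the network, and suppose that flows $g$ and $g'$ cross. Replace the crossing with a product node whose inputs both equal $B$, using $2B$ new supplies. Split $g+X_1$ among $B$ new drains, and $g'+X_2$ among $B$ more. Here~\eqref{eq:prod} says just that $X_1+Y_2=X_2+Y_1=B$. So the new drains are full exactly if $Y_2=g$ and $Y_1=g'$, and these outputs continue the two flows.

There are still as many drains as groups, so every solution fills all drains. Hence the main mode is solvable, with universal supplies $x_i$ and $1-x_i$, if and only if $f(x,y)=0$ for some $y\in[0,1]^m$.

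A solution survives a decrease of the supplies. Indeed, if the inputs of a product node decrease, keep $t$, and scale $s$ in proportion to $h_2$ if $s>0$ and to $h_1$ if $s<0$. The outputs stay non-negative and do not increase, so we can proceed in topological order.

\smallskip
{\bfseries\noindent The other modes.}
Insert a split just before each drain. With a tree of sum nodes, collect the new outputs of these splits, the heads of the drains, and the outputs $X_1$ of the halving nodes. Connect the root of this tree, by a tree of splits, to the tails of all supplies. The new edges are off in the main mode. Draw them so that they cross no supply, drain or loose edge, and replace each crossing with a sum node followed by a split. This does not affect the main mode.

Call an edge {\em ordinary} if it is not a supply, a drain or loose. A {\em route} is a directed walk whose inner edges are ordinary, and which continues from $h_j$ to $X_j$ at each product node that is not a split. Let $S(e)$ be the set of supplies reachable from $e$ by a route. If $e$ is a drain, or an ordinary edge used in the main mode, then $S(e)$ contains all supplies.

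We list a mode $(e,S)$ for each ordinary $e$ with $S=S(e)\neq\emptyset$, and for each drain $e$ and each group $S$. In this mode $e$ is a source, the edges in $S$ are sinks, the other edges of a search tree of routes from $e$ to $S$ pass, and everything else is off. Taking $t=1$ and $s=0$ in~\eqref{eq:prod} shows that flow can be sent along routes.

For $(ii)$, take a counterexample $x\in(0,1)^n$ and the corresponding supplies. Give each drain capacity $1+\varepsilon$, and all remaining edges the total supply plus $1$.

For $(i)$, let capacities $c$ be given. Call an ordinary edge {\em narrow} if $c(e)\leq c(S(e))$. If there are narrow edges, let $e$ be one of least capacity. Then $(e,S(e))$ is solvable, since an edge $e'$ of the tree has to carry at most $\min(c(e),c(S(e')))\leq c(e')$. If there are none, no ordinary edge can be overloaded by flow bound for the supplies, so $(e,S)$ is solvable whenever $c(e)\leq c(S)$ for a drain $e$ and a group $S$. In the remaining case we can rescale so that every group has capacity at most $1$ and every drain at least $1$. Since $\Phi$ is true and supplies may be decreased, the main mode has flows that respect the drains. These flows are at most the total supply, so they respect the ordinary edges as well.
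\end{proof}

\section{Building the Graph}\label{sec:graph}

We describe the graph by a {\em sketch}. This is a planar drawing with curved edges, in which each edge is either $x$-monotone and contained in a {\em strip} $[i,i+1]\times\RN$, or is a vertical segment on a line $x=i$, for an integer $i$. The $x$-coordinate is called the {\em level}. Sketches may be deformed vertically at will, so only levels and vertical orders matter. All gadgets may be reflected in either axis.

\subsection{Rods, Shuttles and Clamps}

A {\em string} is a path whose inner vertices have degree $2$. To sketch it along a curve we need a vertex at each integer level and at each change of horizontal direction. Spare vertices can be put anywhere on the curve.

To {\em brace} a $4$-cycle $badc$, we put a path $buwd$ inside it and join both $u$ and $w$ to $a$ and to $c$. The result is an octahedron without the edge $bd$, and the next lemma is a quantitative form of Ringel's obstruction~\cite{R}.

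\begin{lemma}\label{lem:brace}
Let $badc$ and $ba'dc$ be braced $4$-cycles on the two sides of the path $bcd$. For all $M,\delta>0$ their twelve faces can be given positive areas of total at most $\delta$ such that $[b,c,d]\geq M$ in every realizing drawing.
\end{lemma}

\begin{proof}
By scaling, it suffices to achieve total area at most $6$ and $[b,c,d]\geq M-3$ for large $M$. Give $cbu$ and $cwd$ area $1$, give $auw$ area $1/M$, and give the other three faces in $badc$ a small area $\gamma$. Treat $ba'dc$ alike. One of the two quadrilaterals, say $badc$, has an angle of at least $\pi$ at $c$, and so lies in the triangle $abd$. It is enough to show that $A=[a,b,d]>M$ if $\gamma$ is small.

Otherwise we can normalize $abd$ by area-preserving affine maps and take a limit as $\gamma\to0$. In the limit $u=a+\alpha(b-a)$, $w=a+\beta(d-a)$ and $c=(1-s)u+sw$, with $\alpha,\beta,s\in[0,1]$. Then $\alpha\beta A=1/M$, and
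\[1=[c,b,u]\,[c,w,d]=(1-\alpha)s\beta A\cdot(1-\beta)(1-s)\alpha A\leq\frac{A}{4M}\leq\frac14,\]
a contradiction.
\end{proof}

A {\em rod} of length $k\geq2$ consists of a path $v_0\cdots v_k$, its {\em spine}, and a {\em joint} at each inner vertex, on alternating sides of the spine. The joint at $v_i$ has vertices $a,c,a'$, in this order outwards from $v_i$, each adjacent to $b=v_{i-1}$ and $d=v_{i+1}$. We brace $badc$ and $ba'dc$ and add the edge $v_ia$. The triangles $bv_ia$ and $dv_ia$ are {\em plates}, with {\em base} $v_ia$.

In a sketch, the spine runs through consecutive integer levels, $a,c,a'$ are at the level of $v_i$, and the inside of each braced cycle is replaced with a vertical edge $ac$ or $a'c$. At each level a rod has an outermost vertex on either side, and this is where we attach things to it. We {\em fasten} two neighboring rods by identifying their facing vertices at two levels that differ by $2$. With fastened rods we can follow any polygonal tree whose nodes and bends are at well separated integer levels.

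A {\em shuttle} of size $\ell\geq4$ at level $b$ connects two rods, one above the other. It consists of two {\em elbows}. Each elbow is a pair of rods with a common end, its {\em tip}, whose other ends are identified with vertices of the upper and the lower rod. The left elbow is attached at level $b$ and its rods have length $\ell$. The right elbow is attached at level $b+3$ and its rods have length $\ell+1$. A string of length $4$ joins the tips. The shuttle has two sketches, with one elbow nested in the other, in which the tips are at the levels
\[(b-\ell,\ b-\ell+2)\qquad\text{or}\qquad(b+\ell,\ b+\ell+4).\]
We call these its left and right {\em positions}.

A {\em clamp} of size $n$, facing right at level $0$, is a stack of rods $T_0,\ldots,T_{n+1}$, with consecutive rods connected by shuttles of size $n$ at level $-n-10$. The rods $T_0,\ldots,T_n$ end at level $0$, and $T_{n+1}$ ends at level $-n-7$. The clamp holds a {\em petal}, which is a face $v_0v_1\cdots v_nm$. Its {\em root} $v_0$ is the end of $T_0$, and $m$ is its {\em apex}. For $1\leq k\leq n$, two strings of length $2n+8$ run from $v_k$ along the two sides of $T_k$ to the right tips of the two shuttles at $T_k$.

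The petal is {\em pinned} if $v_0,\ldots,v_n$ are all at level $0$. In the sketch of a pinned petal the shuttles are in the left position, the strings are taut, and the petal is a triangle with a vertical side and with its apex in the strip $[0,1]$. In this sketch we let the end of $T_k$ coincide with $v_k$; they will be separated in Section~\ref{sec:complete}.

\subsection{Cells and Chambers}

Let $\lambda\geq1000$ be an integer, to be fixed below. Draw the network with polygonal edges so that all nodes and all changes of horizontal direction occur at distinct multiples of $100\lambda$. Let all inputs of a node arrive from the left, let $X_1$ and $X_2$ leave to the left, and let all other outputs leave to the right. Subdivide the edges at all multiples of $\lambda$ with sum nodes, which we call {\em plain}. A node at level $i$ will occupy the strip $[i,i+1]$. Each piece of a subdivided edge is replaced with a {\em cell}.

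We describe a cell whose head occupies $[0,1]$, whose tail occupies $[-\lambda,1-\lambda]$, and which lies below its head; see Figure~\ref{fig:cell}. It has two {\em bridges}, which are paths $pmq$ and $p'm'q'$ with $p,q,p',q'$ at the levels $0,1,50,51$. It has five petals.
\begin{center}
\begin{tabular}{c|c|c|l|l|r}
petal & root & apex & side of bridge & clamp lies & size\\ \hline
$L$ & $p$ & $m$ & below & to the left & $200$\\
$R$ & $q$ & $m$ & below & to the right & $200$\\
$C$ & $p'$ & $m'$ & above & to the left & $20$\\
$D$ & $p'$ & $m'$ & below & to the left & $20$\\
$W$ & $q'$ & $m'$ & above & to the right & $3\lambda$
\end{tabular}
\end{center}
The clamps of $C$ and $D$ share $T_0$.

\begin{figure}[htb]
{\small
\begin{verbatim}
                            chamber
          =================p---m---q=================
          |  clamp of L    | L/ \R |    clamp of R  |
          |                | /   \ |                |
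 =========| . . . . . . . . cables . . . . . . . . .|============
 <- tail                                                        |
 ======================|              | \   / |                 |
                       |  clamp of C  | C\ /W |    clamp of W   |
                       ===============p'--m'--q'=================
                       |  clamp of D  | D/     box   //
                       |              | /           //
                       ==============================
\end{verbatim}}
\caption{The head end of a cell, not to scale. Double lines are rods.}\label{fig:cell}
\end{figure}

The boundary of the cell starts at the tail and follows a wall of rods to the clamp of $L$. It climbs through the shuttles of that clamp, follows $T_0$ to $p$, crosses the bridge to $q$, follows $T_0$ of the clamp of $R$, and descends through its shuttles. Another wall leads to the top of the clamp of $W$. The boundary descends through the shuttles there, returns along $T_0$ to $q'$, crosses to $p'$, follows $T_0$, climbs through the shuttles of the clamp of $C$, and follows a third wall back to the tail. The cell is the union of the enclosed faces. It contains $L$, $R$, $C$ and $W$. The petal $D$ lies in the {\em box} of the cell, which is closed off by a rod running from the bottom of its clamp to level $60$, where it is fastened to the rod ending in $q'$.

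At every node there is a {\em chamber} between the bridges $p_1m_1q_1$ and $p_2m_2q_2$ of the input cells, the first of which lies below and the second above. The chamber belongs to the output cells.

At a product node we add a rod that ends in a vertex $p_0$ between $p_1$ and $p_2$, coming from the left, and a rod that ends in a vertex $q_0$ between $q_1$ and $q_2$, coming from the right. A vertex $o$, adjacent to $p_0,m_1,q_0,m_2$, divides the chamber into four parts. These are the tail ends of the cells $X_1$ (lower left), $Y_1$ (lower right), $X_2$ (upper left) and $Y_2$ (upper right). The walls of these cells start with the rods that end in the $p_j$ and $q_j$.

At a sum node the chamber is undivided. A missing bridge is replaced with a rod, and a side on which no cell leaves is closed with a vertical edge. At a plain node, the output leaves on the side from which the input arrives. If the edge of the network turns there, that is what we need. If it goes straight on, the output cell makes a U-turn, which in the coordinates of Figure~\ref{fig:cell} looks as follows. The rod above the chamber, its {\em lid}, starts at level $-10$ and continues to the right as the lower wall of the output cell. The upper wall is fastened at the levels $-12$ and $-10$ to the rod ending in $p$, and passes above the lid. So the output cell goes around the end of the lid, which lies in its interior. In a sketch we let that end coincide with the vertex at level $-10$ where the walls meet.

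A cell extends less than $7\lambda$ beyond its head, and by reflecting it we can put this protrusion on either side of the edge. For the last ten cells before a turn we choose the outside of the turn. For the last ten cells before a node with two inputs we choose the side facing away from the other input. The protrusions then run alongside the edges, overlapping like shingles, and meet no obstacle. Elsewhere we make sure that the first straight piece of each edge has, near its middle, one cell lying below its head and one lying above it.

\subsection{Controlling the Clamps}

The four states of Section~\ref{sec:flows} have counterparts for cells, and there is a fifth state. Each requires certain petals to be pinned.
\begin{center}
\begin{tabular}{l|l}
pass & $L$ and $R$\\
source & $L$, $R$ and $W$\\
sink & none\\
off & $W$\\
test & $W$, and one of $C$ and $D$
\end{tabular}
\end{center}
The cells {\em implement} a mode if each source edge has one cell in the source state, the first cell of each sink or off edge is in the state of that edge, and all other cells pass. A set of petals is {\em admissible} if pinning them puts some cell into the test state or implements a listed mode. We now force the pinned petals to be admissible.

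Take a $3$-CNF formula of polynomial size, with a variable for each petal and with auxiliary variables, whose satisfying assignments restrict to exactly the admissible sets. Draw its incidence graph, with an extra curve from each petal variable to the back of its clamp. That curve counts as a negative occurrence. The curves may cross a cell only as {\em cables}. A cable enters just below the clamp of $L$, passes below $L$ and $R$ and above $C$ and $W$, and leaves just below the clamp of $R$. The curves cross each other only outside the cells, and we remove these crossings with Lichtenstein's crossover gadget~\cite{L}. As in~\cite{L}, we replace each variable with a cycle of copies that imply one another. Each copy has three occurrences, so we can let its positive occurrences leave to the left and its negative ones to the right.

Two devices implement this drawing.
\begin{itemize}
\item A {\em link} is a string between the facing tips of two shuttles. It is one edge too short for both shuttles to point away from each other. In the other three cases it has many spare vertices.
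\item A {\em gate} at level $0$ is a rod of length $20$ with four strings. Two of them lead from its two ends to two shuttles on the left, and two lead from both ends to one shuttle on the right. Each string just reaches level $0$ when its shuttle points away from the gate. So the three shuttles cannot all point away. If one does not, the rod can be sketched with one end at level $0$ and the other at level $20$ or $-20$. For a gate with fewer shuttles, we tie the unused strings to fixed rods.
\end{itemize}
A variable becomes a shuttle, with left meaning true. Each clause, and each change of direction of a curve, becomes a gate. On the monotone pieces of the curves we place shuttles joined by links, at least one on each piece outside the cells, and one in the wall at either end of each cable. The last shuttle on a curve to a clamp is linked to all shuttles of the clamp. All the new shuttles have size $20$.

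A false literal pulls all shuttles on its curve towards the variable. So the positions of the variables have to satisfy the formula, and a true petal variable pulls back the shuttles of its clamp. Conversely, for every admissible set there are positions that respect all links and gates, pull back the clamps of that set, and leave all other clamps in the forward position.

Finally, in each face formed by the cells and the curves, we connect the walls and the rods carrying the shuttles by a tree of fastened rods. The rods other than those of elbows and gates are called {\em fixed}. The fixed rods belonging to one face of the network are now connected through fastenings and shuttles, and we call them the {\em frame} of that face. At a plain node, $p$ and $q$ belong to the frames on the two sides of the edge, and the lid of a U-turn belongs to the frame of $q$. We extend the outer frame by a rod lying above everything else.

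The curves and trees need only polynomially many bends, and their shape does not depend on $\lambda$. So for a polynomial $\lambda$ there is room for all the gadgets of constant size. We call the resulting plane graph the {\em machine}.

Let $K$ be twice the number of its vertices, plus $10$. The outer cycle of the graph $G$ consists of two paths of length $K$ with common ends. Inside we stack $16K^3$ copies of the machine. Each copy lies between two rods of its own, of length $K$, which have the same ends as the outer paths. One edge joins the top rod of the copy to the middle of the upper of these rods. The graph $G$ is connected and can be constructed in polynomial time.

\begin{proposition}\label{prop:sound}
If $\Phi$ is false, then $G$ is not area-universal.
\end{proposition}

\begin{proposition}\label{prop:complete}
If $\Phi$ is true, then $G$ is area-universal.
\end{proposition}

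\begin{proof}[Proof of Theorem~\ref{thm:main}.]
Membership in \FER\ is shown in~\cite{DKMR}. Hardness follows from Theorem~\ref{thm:SS} and the two propositions.
\end{proof}

\section{Reading a Drawing}\label{sec:sound}

In this section we prove Proposition~\ref{prop:sound}. Suppose that $\Phi$ is false and $G$ is area-universal. Fix a small real $\varepsilon>0$ and an infinitesimal $\tau>0$, and take a drawing with the following areas.
\begin{itemize}
\item On the two rods enclosing a copy, the plates facing away from the copy have area $1$.
\item The plates of the machines have area $\tau^2$.
\item In a cell on an edge $e$, with $c=c_\varepsilon(e)$, the petals $L$ and $R$ have area $\tau^3c/2$, and $C$, $D$ and $W$ have area $\tau^3(c+\varepsilon^2)$.
\item The braced cycles have the areas of Lemma~\ref{lem:brace} for $M=1/\tau$ and $\delta=\tau^4$. All other faces have area $\tau^4$.
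\end{itemize}
The total area is finite. So, by Lemma~\ref{lem:brace}, any three consecutive vertices of a spine span a triangle of infinite area.

\subsection{Finding the Levels}

Consider an edge of one of the enclosing spines, other than its first and last. A {\em chart} for this edge is an area-preserving affine coordinate system $(\xi,\eta)$ in which the edge runs from $(0,0)$ to $(1,0)$, and each of its two neighbors on the spine is a vector $H(\beta,1)$ with $H$ infinite and $\beta$ finite. Charts need not exist, and this is why we took many copies.

\begin{lemma}\label{lem:charts}
For some copy, all these edges of both enclosing spines have charts.
\end{lemma}

\begin{proof}
Cut the outer polygon into fewer than $2K$ triangles. Each edge $e$ in question borders a plate $T_e$ of area $1$, which meets one of the triangles, $\Delta$, in appreciable area. Use area-preserving coordinates, depending only on $\Delta$, in which $\Delta$ has finite vertices. Then $T_e$ has finite vertices as well. The standard parts of the finite points of any of the triangles form a convex set of finite area, which is bounded or lies in a line. This gives a set $\mathcal L$ of fewer than $2K$ lines.

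Both neighbors of $e$ span an infinite area with $e$, so they are infinitely long. Their standard parts are therefore rays, and these lie on lines of $\mathcal L$. One of the neighbors forms a plate of area $1$ with the base of $T_e$, so its line contains that side of $\st(T_e)$. If the other ray is not parallel to $\st(e)$, a finite change of coordinates gives a chart. Otherwise two sides of $\st(T_e)$ lie on lines of $\mathcal L$.

The triangles $\st(T_e)$ have disjoint interiors, so each pair of lines serves at most four of them. Hence fewer than $2K\cdot4\cdot2K^2=16K^3$ edges lack a chart.
\end{proof}

From now on we only consider this copy. Let $P_0\cdots P_K$ and $Q_0\cdots Q_K$ be the two spines, and let $\Gamma$ be the polygon between them. Call a quantity {\em small} if it is $O(\tau^2)$. The area of $\Gamma$ is small.

\begin{lemma}\label{lem:strips}
The segments $P_iQ_i$ cut $\Gamma$ into pieces $\Gamma_0,\ldots,\Gamma_{K-1}$. For $1\leq i\leq K-2$, in a chart of $P_iP_{i+1}$, the points $Q_i$ and $Q_{i+1}$ are at a small distance from $P_i$ and $P_{i+1}$, respectively.
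\end{lemma}

\begin{proof}
Triangulate $\Gamma$. There is no ear at an inner vertex of a spine. So the triangles form a sequence from $P_0$ to $P_K$, in which each step advances by one vertex on one of the spines.

Say that two points are {\em near} in a chart if their distance is small. In the chart of an edge, a point that forms small triangles with that edge and with one of its neighbors is near their common end. This remains true if we replace the edge itself with a segment whose ends are near its ends.

We show by induction that $P_iQ_i$ is a diagonal and that $[P_{i-1},P_i,Q_i]$ and $[Q_{i-1},Q_i,P_i]$ are small. This holds for $i=1$. Let $i\leq K-2$. By symmetry, the next triangle is $P_iQ_iP_{i+1}$. Then $Q_i$ is near $P_i$ in the chart of $P_iP_{i+1}$. So it is not near $P_{i+1}$, and the following triangle cannot be $Q_iP_{i+1}P_{i+2}$. It is therefore $Q_iP_{i+1}Q_{i+1}$.

If the triangle after that contains $P_{i+2}$, then $Q_{i+1}$ is near $P_{i+1}$. Otherwise it contains $Q_{i+2}$. Then, in the chart of $Q_iQ_{i+1}$, the point $P_{i+1}$ is near $Q_{i+1}$, and hence $P_i$ is near $Q_i$. In both cases all triangles on $P_i,Q_i,P_{i+1},Q_{i+1}$ are small. This completes the induction. It also shows that each $Q_i$ forms small triangles with both spine edges at $P_i$, which gives the last claim.
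\end{proof}

Let {\em chart $i$} be a chart of $P_iP_{i+1}$. Define the {\em level} of a point of $\Gamma_i$ as $i+\st(\xi)$ in chart $i$, and as $1$ and $K-1$ on the two end pieces. Levels have three properties.
\begin{itemize}
\item[(a)] The levels of the ends of an edge lie in a common interval $[i,i+1]$.
\item[(b)] If these two levels differ, then in chart $i$ both ends have finite $\xi$ and small $\eta$.
\item[(c)] The level of an interior point of a union of faces lies between the least and the greatest level of a vertex on its boundary.
\end{itemize}
For (a), use affine coordinates with $P_i=(0,0)$, $P_{i-1}=(0,1)$ and $P_{i+1}=(1,0)$. In them $\Gamma_{i-1}$ and $\Gamma_i$ are infinitely close to the two axes, and $P_iQ_i$ is infinitely close to the origin. So a segment crossing $P_iQ_i$ cannot extend appreciably into both pieces.

For (b), the line through the edge has small slope and small intercept in chart $i$. An end outside $\Gamma_i$ lies in an adjacent piece, and so at a small distance from the line through the neighboring spine edge. That line has direction $(\beta,1)$, which gives the claim.

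For (c), every point can be joined to the boundary of $\Gamma$ by a path of constant level, and this path meets the boundary of the union.

By (a) and the choice of $K$, the machine stays away from the end pieces.

For a petal $F$ and real $t\in(0,1)$, let the {\em width} of $F$ at level $i+t$ be the standard part of $\tau^{-3}$ times the length of $F\cap\Gamma_i\cap\{\xi=t\}$. From here on we measure the areas of petals in units of $\tau^3$.

\begin{lemma}\label{lem:rods}
The spine of every rod of the machine runs monotonically through consecutive integer levels, and the vertices $a,c,a'$ of a joint are at the level of its spine vertex. Widths are finite, and the area of a petal is the integral of its width.
\end{lemma}

\begin{proof}
A plate has area $\tau^2$, so its vertices do not all have the same level. By (a) and (b), it belongs to one strip, and in the chart of that strip its vertices have finite $\xi$ and small $\eta$. The two plates of a joint belong to different strips, since $[b,v_i,d]$ is infinite. So their base is at the integer level $j$ between these strips. Its two vertices form small triangles with both spine edges at $P_j$, so they are near $P_j$ in both charts.

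For $\tau^{3/2}\leq\xi\leq1-\tau^{3/2}$, the vertical cross-section of $\Gamma_i$ is a linear function of $\xi$, and that of each plate of the machine is convex. So the cross-section of the rest is concave. It is non-negative and has integral $O(\tau^3)$, so it is $O(\tau^3)$. A plate whose third vertex had a non-integer level would give this function a change of slope of order $\tau^2$ at an appreciable distance from both ends, which is impossible. Hence each plate spans its strip. This proves the claim about spines, and (a) gives the claim about joints.

The cross-sections of petals are piecewise linear and $O(\tau^3)$, and the omitted part of $\Gamma_i$ has area $O(\tau^{7/2})$. This gives the last sentence.
\end{proof}

\subsection{Running the Machine}

\begin{lemma}\label{lem:machine}
After a translation and possibly a reflection of the levels, all fixed rods are at the levels they have in the sketch, and the set of pinned petals is admissible.
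\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rods}, the levels of a rod determine those of any rod fastened to it. Consider a shuttle of size $\ell$ whose upper rod is as in the sketch. The two attachment points on the lower rod are displaced by an element of $\{0,\pm2\ell\}$ and an element of $\{0,\pm(2\ell+2)\}$. They are three levels apart, so the displacements differ by $0$ or $6$. As $\ell\geq4$, both are $0$. The string between the tips then forces one of the two positions. So each frame is as in the sketch, up to a translation and reflection of its own.

Consider the frames on the two sides of an edge of the network. At each plain node the levels of $p$ and $q$ differ by at most $2$. Using two such nodes, we see that the frames have the same direction and that their translations differ by at most $3$.

Now take a plain node near the middle of the first straight piece, in the coordinates of Figure~\ref{fig:cell}, and let the frame of $p$ be in place. The boundary vertices of the output cell that belong to the frame of $q$ are sketched at levels at least $0$. It follows that all boundary vertices of that cell have level at least $-10$. By (c), so does the end of the lid. Hence the frame of $q$ is not displaced to the left. At a node whose input cell lies on the other side the two frames exchange roles, so there is no displacement at all. Thus all frames agree.

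Links and gates now work as described, by (a) and Lemma~\ref{lem:rods}. So the clamps of an admissible set of petals are pulled back. In such a clamp the strings force $v_k$ to level at most $0$, and their other vertices to level at most $-1$. The end of $T_k$ has level $0$. It is enclosed by the two strings at $v_k$, two elbow rods, and a path across $T_k$ where these are attached. On this cycle only $v_k$ can reach level $0$, so by (c) it does.
\end{proof}

Identify a strip with $[0,1]$. For $0<t<1$, let $\Lambda_t$ be the {\em tent} of integral $1$ that vanishes at $0$ and $1$ and is linear on either side of $t$. Two pinned petals of areas $A$ and $B$, rooted on opposite sides of the strip and with a common apex at $t$, have total width
\[V(x)=\frac{2A}{t^2}\max(t-x,0)+\frac{2B}{(1-t)^2}\max(x-t,0).\]
Comparing the values at $0$, $t$ and $1$ shows that
\begin{equation}\label{eq:tent}
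V+\kappa\Lambda_t\ \text{ is linear, where }\ \kappa=A\frac{1-t}{t}+B\frac{t}{1-t}\geq2\sqrt{AB}.
\end{equation}

We use two more facts. First, the cross-section of a union of faces is a signed sum of the heights of its boundary edges. Rod edges and plates contribute linear functions, and the other faces, except for petals, are negligible. So if the boundary edges over a strip are rod edges and bridges, the total width of the petals inside is a linear function plus a multiple of a tent for each bridge. Second, if such a sum is non-negative, then so is its linear part, because tents vanish at both ends. Its integral is then at least the sum of the coefficients of the tents.

\begin{proof}[Proof of Proposition~\ref{prop:sound}.]
No cell is in the test state. Otherwise, say $W$ and $C$ are pinned. Both have positive area, so their apex is strictly inside the strip $[50,51]$. Over this strip, the union of the cell and its box is bounded by rods. By~\eqref{eq:tent}, the petals $L$, $R$ and $D$ then have total area at least $2(c+\varepsilon^2)$. But their total area is $2c+\varepsilon^2$. The same argument applies with $C$ and $D$ exchanged.

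By Lemma~\ref{lem:machine}, the cells therefore implement a listed mode. For a cell $Z$, let $a_Z$ be the area of $W$ over the strip of its tail. The other petals of $Z$ have too few edges to reach that strip, and $C$ cannot reach the strip of the head.

If $Z$ passes or is a source, then $L$ and $R$ are pinned, with apex at some $t_Z\in(0,1)$. Let $\kappa_Z\geq c$ be the value in~\eqref{eq:tent}. Define $h_Z$ by writing the total width of the petals of $Z$ over the strip of the head as a linear function minus $h_Z\Lambda_{t_Z}$. Then $W$ has area at least $\kappa_Z-h_Z$ over that strip. This area is at most $c+\varepsilon^2-a_Z$, and for a source both this area and $a_Z$ are $0$.

If $Z$ is a sink or off, put $h_Z=0$ and $\kappa_Z=c$. We have $a_Z\leq c+\varepsilon^2$ for a sink, and $a_Z=0$ if $Z$ is off. In all four cases
\begin{equation}\label{eq:cell}
h_Z\geq a_Z+\sigma_Z+(\kappa_Z-c)-\varepsilon^2,
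\end{equation}
where $\sigma_Z$ is $c$ for a source, $-c$ for a sink, and $0$ otherwise.

A bridge bounds the output cells of its node from the other side. So the total width of their petals over the strip of the node is a linear function plus $\sum h_Z\Lambda_{t_Z}$, summed over the inputs. Hence
\begin{equation}\label{eq:node}
\sum_{\text{outputs }Z}a_Z\ \geq\sum_{\text{inputs }Z}h_Z.
\end{equation}
If an input is a sink or off, the node is plain and~\eqref{eq:node} is trivial. If there is no output, we apply the same argument to the chamber.

Let $N$ be the number of cells. Adding up all of~\eqref{eq:cell} and~\eqref{eq:node} shows that the mode has excess at most $N\varepsilon^2$. For $\varepsilon<1/N$ it is the main mode, by Proposition~\ref{prop:flows}$(ii)$.

Let $\varepsilon\to0$. The excess of the main mode tends to $0$. So the slack in each of~\eqref{eq:cell} and~\eqref{eq:node} tends to $0$, and so does each $\kappa_Z-c$, which means that $t_Z\to1/2$. Along a subsequence all $a_Z$ and $h_Z$ converge. Give each edge of the network the limit of $a_Z$ in its first cell as inflow, and the limit of $h_Z$ in its last cell as outflow. These flows satisfy the conditions of the main mode for $c_0$ at all edges and all sum nodes.

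At a product node, the linear part of the width of the chamber tends to $0$. So after a shear, with heights measured in units of $\tau^3$, the chamber converges to the quadrilateral
\begin{equation}\label{eq:kite}
(0,0),\quad(1/2,-2h_1),\quad(1,0),\quad(1/2,2h_2).
\end{equation}
Along a further subsequence, $o$ converges to a point $(t,4s)$ in it. The areas of the four parts of the chamber converge to those of the triangles that this point forms with the four sides, and these are the values in~\eqref{eq:prod}. So the main mode is solvable for $c_0$, contradicting Proposition~\ref{prop:flows}$(ii)$.
\end{proof}

\section{Realizing the Areas}\label{sec:complete}

It remains to prove Proposition~\ref{prop:complete}. We first realize the areas strip by strip, and then bend the strips into a zigzag.

\subsection{Bending the Strips}

A {\em layout} of $G$ is like a sketch, but its edges are straight, the braces are present, and a vertex at an integer level has two heights, one for each adjacent strip. Each strip has to be drawn without crossings, and the vertices of an integer level have to come in the same order on both sides. The area of a face is the sum of its areas in the strips. A layout is {\em regular} if the map from its coordinates to the areas of the inner faces has a surjective derivative. Here the coordinates are all heights and all non-integer levels.

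\begin{lemma}\label{lem:bend}
The areas of a regular layout are realized by a drawing of $G$.
\end{lemma}

\begin{proof}
Let $z$ be a continuous function with slope $(-1)^i$ on $[i,i+1]$, and let $z_i$ be the linear function agreeing with it there. Map the strip $[i,i+1]$ into the plane by the area-preserving shear $(x,y)\mapsto(x,y+Hz_i(x))$, where $H$ is large. A vertex at level $i$ with heights $y^-$ and $y^+$ is placed at the intersection of the lines $y=y^-+Hz_{i-1}(x)$ and $y=y^++Hz_i(x)$. In the coordinates of either strip, this moves it horizontally by $\pm(y^+-y^-)/(2H)$.

The signed areas of the faces are now polynomials in the coordinates and $1/H$, and for $1/H=0$ they are the areas of the layout. By the implicit function theorem, a change of the coordinates by $O(1/H)$ restores these areas exactly.

Triangulate the inside of the layout strip by strip. For large $H$ every triangle keeps its orientation, and the two outer paths remain $x$-monotone, one above the other. A piecewise linear map of a disk with these properties is injective, so we have a drawing of $G$.
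\end{proof}

We change the areas of a layout by {\em stretching}. A {\em cut} is an $x$-monotone curve across a strip, whose interior meets the graph only in vertices. Take cuts $\gamma_1,\ldots,\gamma_k$ in one strip, from bottom to top, and $t\in(0,1)$. Take continuous functions $g_j\geq0$, linear on either side of $t$, such that $g_j$ vanishes where $\gamma_j$ meets a vertex, and $\sum g_j$ is linear. Suppose that no edge between $\gamma_1$ and $\gamma_k$ crosses level $t$ in its interior.

Lift everything between $\gamma_j$ and $\gamma_{j+1}$ by $g_1+\cdots+g_j$, and everything above $\gamma_k$ by the full sum. Edges stay straight, vertical orders are preserved, and the other strips are not affected. A face gains the integral of $g_j$ over the part of $\gamma_j$ that it contains.

In particular, call a face {\em open} if it contains a cut at least one end of which is not a vertex. With a single linear function we can increase the area of an open face by any amount, without changing any other area.

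\subsection{Choosing a Layout}

\begin{proof}[Proof of Proposition~\ref{prop:complete}.]
Let positive areas be given. We denote the area of a petal by its name. Faces other than petals, plates and faces of braced cycles are {\em fillers}. We treat each copy of the machine separately.

\smallskip
{\bfseries\noindent Choosing the pinned petals.}
If some cell has $L+R\geq W$, we pin $W$ and the smaller of $C$ and $D$ in that cell, and nothing else. Otherwise, give each cell the capacity $L+R$, and each edge of the network the least capacity of its cells. By Proposition~\ref{prop:flows}$(i)$ some mode has a solution. We pin just the petals needed to implement that mode, using a cell of least capacity as the source on each source edge. This gives each cell an inflow and an outflow. In both cases the pinned set is admissible.

\smallskip
{\bfseries\noindent The sketch.}
Put the shuttles, links and gates into the corresponding positions. We sketch a petal that is not pinned as a thin finger. It starts at the edge $v_0m$, and the path $v_0\cdots v_nm$ runs out along one side and back along the other. The fingers take the following courses.
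\begin{itemize}
\item $L$ and $R$ run to the right, below the clamp of $R$ and above the cables, to just beyond level $52$.
\item $D$ runs to the right inside the box, equally far.
\item $C$ runs equally far to the right, above the clamp of $W$, if $W$ is pinned. Otherwise it runs two levels to the left, above its own clamp.
\item $W$ runs to the left below the cables, through the strip of the head, and along the cell into the chamber at its tail.
\end{itemize}
The sizes $200$, $20$ and $3\lambda$ provide enough vertices for this. The strings of such a petal start six levels behind its root, since the shuttles are in the forward position. They leave the clamp and follow the path $v_0\cdots v_n$ in parallel, each until it reaches its vertex. They leave the clamp in the order of their ends, so they do not cross, and each needs at most $n+8$ of its $2n+8$ edges.

Where the apex of a pinned petal is at $t$, we give all fingers, their strings and the cables of that cell a vertex at $t$. We take $t=1/2$, with one exception mentioned below. At a lid, we let everything that turns around its end do so at the point where that end is sketched. So nested ends coincide at the lids and at the pinned petals, and for now we treat each such point as one vertex.

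A planar drawing with monotone edges can be made straight-line without changing the levels of the vertices or the order along each level~\cite{EFLN,PT}; see~\cite[Theorems 1--3]{B} for this formulation. Apply this to the sketch. Each plate, and each of the two triangles replacing a braced cycle, is open: it spans a strip and has a vertical side. Each finger and each filler is open as well, since it contains a lane across a whole strip. The fillers are the gaps between the rods, strings and fingers, which all extend over at least two strips, and the chambers without output, which have vertical sides.

Let $\delta>0$ be sufficiently small in terms of the prescribed areas, and scale the heights so that they are much smaller than $\delta$. All areas are now close to $0$.

\smallskip
{\bfseries\noindent The pinned petals.}
At each bridge with pinned petals, take a cut through them and their apex. Use the function $V$ on it, with $A$ and $B$ the areas that these petals still lack. By~\eqref{eq:tent} we can stretch if we place tents of total area $\kappa$ on further cuts. For $t=1/2$ we have $\kappa=A+B$.

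In the test state, say with $C\leq D$, we have $\kappa\leq W+C\leq L+R+D$. The fingers $L$, $R$ and $D$ cross the strip. We put tents into them that keep them below their prescribed areas, and put a remainder of at most $O(\delta)$ into a filler of the cell. The case $D<C$ is the same.

If $W$ is pinned but $C$ and $D$ are not, we have $A=0$. This is the exception: we choose $t$ to be a rational so small that $\kappa<\delta$, and put the tent into $C$.

Suppose that $L$ and $R$ are pinned. Temporarily erase everything inside the chamber at the head. If the cell has outflow $h$, put a tent of area $\min(h+\delta,\kappa)$ into the chamber, and the rest into the finger $W$. For a source nothing is left. When this has been done for all inputs, the chamber is convex. Up to a shear it is within $O(\delta)$ of~\eqref{eq:kite}, with $h_j=0$ for a missing input.

At a product node, put $o$ back inside the chamber, within $O(\delta)$ of the point $(t,4s)$ given by the solution. The four parts then have the areas~\eqref{eq:prod}, up to $O(\delta)$. So at every node the part belonging to an output cell has the inflow of that cell as its area, up to $O(\delta)$. If $W$ is pinned in that cell, the inflow is $0$. Otherwise, redraw the end of $W$ and its strings as nested paths close to the boundary of the part, so that $W$ covers all but $O(\delta)$ of it. This takes only a few of their spare vertices.

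A finger $W$ has now received at most $L+R+O(\delta)$, where $L$ and $R$ refer to its own cell. If the cell passes, it has received its flow at the tail and $L+R$ minus its flow at the head. If the cell is a sink, it has received its inflow, which is at most its capacity. Since $L+R<W$ whenever a mode is implemented, $W$ is still below its prescribed area.

\smallskip
{\bfseries\noindent The other faces.}
Stretch the plates to their areas. In a braced cycle $badc$, stretch the triangle $bac$ to the total area of $abu$ and $cbu$, and $dac$ to the total area of the other four faces.

Next we separate the coinciding ends. Each involves the end of one rod. Move that end towards the midpoint of the nearest joint of the rod, by the fraction $\delta$ of the distance. We compensate in advance by stretching the triangles at that end by the factor $1/(1-\delta)$. Put the vertices that turn around the end onto the vacated segment, in their nesting order. This changes the areas of fingers and fillers by $O(\delta)$.

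All fingers and fillers are still below their prescribed areas. They are open, so we stretch them to these areas. Finally we put the braces back. The vertex $u$ goes onto the segment $ac$, and its height on the side of $b$ divides $bac$ as required. The vertex $w$ is the point of $dac$ that gives $awd$ and $cwd$ their areas. The other height of $u$ then divides $awc$ as required.

We now have a layout of $G$ with the prescribed areas, and we claim that it is regular. The area of an open face can be varied on its own. The area of a pinned petal can be varied by moving $v_n$ vertically in the strip of the apex, which affects only one other face, a filler. The triangles at a moved rod end can be varied by moving the vertices of the joint vertically, which again affects only fillers besides. Within a braced cycle, $u$ and $w$ distribute the two totals freely. So the derivative is surjective, and Lemma~\ref{lem:bend} gives the drawing.
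\end{proof}

\section{Conclusion and Open Problems}

We have shown that \AU\ is complete for the second level of the real hierarchy. In particular, no characterization of area-universal graphs can be checked in the classical polynomial hierarchy, unless that hierarchy contains \FER.

Our graphs have many large faces, and the construction depends on them. Does the problem remain \FER-complete for triangulations? A bounded outer face leaves no room for arbitrarily steep zigzags, so rods would have to be replaced with something else.

Dobbins, Kleist, Miltzow and Rz\k{a}\.{z}ewski~\cite{DKMR} also define a version that allows area $0$ and degenerate drawings. Our proof does not cover it. We use the positive areas of the fillers as slack, and our drawings need not converge as those areas tend to $0$.

Finally, our reduction yields graphs of large treewidth. Is \AU\ solvable in polynomial time for graphs of bounded treewidth?

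\end{document}
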